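\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\textbf{Remark}}
\newtheorem{example}[theorem]{\textbf{Example}}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ab}{\mathbb{A}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\Wc}{\mathcal{W}}
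\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\di}{\mathrm{d}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ind}{\boldsymbol{1}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Law}{Law}
\DeclareMathOperator{\dv}{div}

\title[Dimension-free regularity and Bayesian adaptive control]
{Dimension-free Krylov--Safonov and Evans--Krylov estimates, and classical
solutions in Bayesian optimal adaptive control}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The value function of a Bayesian adaptive control problem is known to be a
viscosity solution of a fully nonlinear second-order HJB equation on a space of
measures. We show that it is a \emph{classical} solution once the controlled
sensor is accompanied by a suitable background observation, however weak. As a
consequence, we characterise all optimal controls and obtain optimal weak
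controls in feedback form. The proof rests on a regularity theory which does not
depend on the dimension. We prove Krylov's estimate, the Krylov--Safonov theorem
and the Evans--Krylov theorem in $\R^n$ with exponents and constants independent
of $n$, for uniformly elliptic diffusion matrices at bounded Hilbert--Schmidt
distance from the identity. This distance need not be small, and the
Krylov--Safonov estimate fails if it is measured in any weaker Schatten norm.
\end{abstract}

\maketitle

\section{Introduction}

A controller who chooses how to observe a hidden signal is steering a probability
measure, her posterior. Her action determines the volatility of this measure, so
the associated HJB equation is both infinite-dimensional and fully nonlinear. In
finite dimensions, the theorems of Krylov--Safonov and Evans--Krylov show that
uniformly elliptic equations of this type have classical solutions, from which
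optimal feedback controls can be read off. Their constants degenerate as the
dimension grows. In this article we remove the dependence on the dimension and
draw the consequences for Bayesian control.

\subsection*{Problem formulation}

A static signal $X$ is observed through
\begin{equation}\label{eq:obs}
\di Y^0_t=h(u_t,X)\,\di t+\di W^0_t,\qquad
\di Y^i_t=\phi_i(X)\,\di t+\di W^i_t,\quad i\ge1 .
\end{equation}
The first channel is controlled and the others form a fixed background. Writing
$\pi_t$ for the law of $X$ given the observations up to time $t$, we minimise
\begin{equation}\label{eq:cost}
J(u)=\E\int_0^\infty e^{-\beta t}k(\pi_t,u_t)\,\di t .
\end{equation}
Cox, K\"allblad and Wang \cite{CKW} introduced this problem with the controlled
channel alone. They identify the value as the unique continuous viscosity
solution of a measure-valued HJB equation and construct nearly optimal piecewise
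constant controls. They also ask whether one can work with feedback controls
directly. A minimiser of the Hamiltonian depends on second derivatives of the
value function, and viscosity theory does not provide those.

\subsection*{Results and methodology}

Our main result, Theorem~\ref{thm:main}, states that the second derivatives in
the HJB equation exist and are continuous, and that the equation holds at every
measure. A control is optimal exactly when it minimises the Hamiltonian, and
every Borel feedback is realised by a weak control. The result covers all the
action sets of \cite{CKW}, with a background of arbitrarily small intensity.
Without a background, the second derivative may jump.

In log-likelihood coordinates the diffusion matrix of the filter is
$\Id+c(v)c(v)^\top$, where $c(v)\in\ell^2$. This suggests studying, in $\R^n$,
the matrices $a$ with
\begin{equation}\label{eq:class}
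a\succeq\lambda\Id,\qquad \|a-\Id\|_{\mathrm{HS}}\le\Lambda .
\end{equation}
Theorems~\ref{thm:KS}--\ref{thm:EK} give the basic estimates of the
non-divergence theory for this class, uniformly in $n$. They make no reference to
filtering, and we regard them as the principal contribution of the article.

The classical proofs use the dimension in three places, and each needs a
substitute.
\begin{itemize}
\item The Aleksandrov--Bakelman--Pucci estimate is replaced by a bound on
relative entropy, which we obtain by differentiating the Wasserstein distance to
a Gaussian. The quantity that appears is $\tr(a-\Id)-\log\det a$, and it is
bounded under \eqref{eq:class}.
\item The Calder\'on--Zygmund decomposition of space is replaced by a stopping
rule along a Brownian path. Gaussian concentration takes over the role of the
doubling property.
\item Evans--Krylov theory usually tests the Hessian against finitely many
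matrices. We instead find a range of scales on which the Hessian is almost
constant along trajectories. A random projection then shows that the constant
does not depend on the trajectory.
\end{itemize}

\subsection*{Related literature}

Three lines of work are relevant.

\smallskip\noindent{\bf HJB equations for controlled filters:}
Viscosity solutions are studied in \cite{L2,GS} for densities and in
\cite{BCFP,CKLS,BEZ,BEHZ} for measures. The paper \cite{CKW} builds on
\cite{CKLS} and on the finite-dimensional analysis in \cite{CKM}. These works
concern existence and uniqueness, and do not give continuous second derivatives.

\smallskip\noindent{\bf Regularity in infinite dimensions:}
Linear equations on Wiener space with constant or H\"older coefficients are
treated in \cite{Gr,CDP,PZ}. The pointwise Harnack inequality can fail in
infinite dimensions \cite{BG}. Smooth solutions of HJB equations are available
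mainly when the diffusion is not controlled; see \cite{FGS}. For controlled
diffusions there are bounds of $C^{1,1}$ type \cite{L1}, and partial
$C^{1,\alpha}$ regularity in finitely many directions \cite{dFS}. We are not
aware of an earlier dimension-free Krylov--Safonov or Evans--Krylov theorem that
does not assume a smallness condition of Cordes type.

\smallskip\noindent{\bf Sources of the method:}
The finite-dimensional theorems are due to Krylov and Safonov \cite{KS}, Evans
\cite{Ev} and Krylov \cite{Kr82}. From \cite{KS} we keep the scheme of growing a
set by a fixed factor, and the stacking of time intervals. From \cite{Ev,Kr82} we
keep the observation that second derivatives are subsolutions. A proof of the
Evans--Krylov theorem without finite families of directions was given in
\cite{CS}, by a different argument. The reading of the
Aleksandrov--Bakelman--Pucci estimate as a change of variables is exploited in
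\cite{Ca}. Our entropy computation uses the Gaussian Monge--Amp\`ere identity as
in \cite{CE,FU}, and is related to the bounds through Stein kernels in
\cite{LNP}. The random projection is the device of Marcinkiewicz and Zygmund. The
passage from an occupation estimate to weak solutions with measurable
coefficients follows \cite[Section~2.6]{Kr80}.

\subsection*{Structure of the article}

Section~\ref{sec:form} sets up the control problem and Section~\ref{sec:res}
states the results. Section~\ref{sec:KS} proves the entropy and hitting
estimates. Section~\ref{sec:reg} derives the regularity theorems from them and
proves the main result.

\subsection*{Notation}

We write $|\cdot|$ for Euclidean and $\ell^2$ norms and $\|\cdot\|$ for the
Hilbert--Schmidt norm. For symmetric matrices we set
$\tn{M}^2=\|M\|^2+(\tr M)^2$. The Gaussian law with mean $x$ and covariance
$t\,\Id$ is $\gamma_{x,t}$, and $\xi$ denotes a standard Gaussian vector.
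Relative entropy is $\Ent(\cdot|\cdot)$ and the quadratic Wasserstein distance is
$\Wc_2$. Constants $C$ may change from line to line. \emph{They never depend on
the dimension $n$.}

\section{Problem formulation}\label{sec:form}

\subsection{Controls and objective}

Let $S$ and $\Uc$ be compact metric spaces, and let $\Pc$ be the space of
probability measures on $S$ with the weak topology. Fix $\beta>0$ and non-zero
functions $\phi_i\in C(S)$, $i\ge1$. Put $\epsilon_i=\|\phi_i\|_\infty$ and
$z\cdot\phi=\sum_iz_i\phi_i$.

\begin{assumption}\label{ass}
\begin{enumerate}
\item $\sum_i\epsilon_i^\theta<\infty$ for every $\theta>0$, and
$\phi_i^2=d^i\cdot\phi$ for vectors $d^i\in\ell^2$ with $\sum_i|d^i|<\infty$.
\item There are continuous maps $c,d:\Uc\to\ell^2$ with
$h(v,\cdot)=c(v)\cdot\phi$ and $h(v,\cdot)^2=d(v)\cdot\phi$.
\item The cost $k$ is continuous on $\Pc\times\Uc$ and, for all $\mu,\nu,v$,
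\begin{gather*}
|k(\mu,v)-k(\nu,v)|\le C\|\mu-\nu\|_{TV},\\
k(\mu,v)+k(\nu,v)-2k\big(\tfrac{\mu+\nu}2,v\big)\le C\|\mu-\nu\|_{TV}^2 .
\end{gather*}
\end{enumerate}
\end{assumption}

Take a filtered probability space carrying independent Brownian motions
$W^0,W^1,\dots$ and an $\Fc_0$-measurable signal $X$ with law $\mu$. As in
\cite{CKW}, a progressive $\Uc$-valued process $u$ is \emph{admissible}, written
$u\in\Ac(\mu)$, if it is progressive for the completed filtration of the
observations \eqref{eq:obs} which it generates. Its cost is \eqref{eq:cost}.

\begin{example}\label{ex}
In \cite{CKW}, $S\subset[-\kappa,\kappa]$ and $h(v,x)=\sum_{j\ge0}v_jx^j$. The
set $\Uc$ is a closed subset of $\{v:\sum_j(R^jv_j)^2\le K\}$ in the product
topology, where $R>\kappa$. For $\kappa<R_0<R$ and \emph{any} $\varepsilon>0$,
parts (1) and (2) of Assumption~\ref{ass} hold with
\[
\phi_i(x)=\varepsilon\, i^{-2}(x/R_0)^{i-1}.
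\]
Part (3) holds for the search cost of \cite[Example~2.2]{CKW}. The verification
is in Appendix~\ref{app}.
\end{example}

\subsection{Measure-valued martingales and likelihood coordinates}

Let $\Zc$ be the separable Banach space of sequences with finite norm
\[
|z|_*=\Big(\sum_i\epsilon_i\Big)^{-1}\sum_i\epsilon_i|z_i| .
\]
It contains $\ell^2$. For $g\in C(S)$ put $\mu^g=e^g\mu/\mu(e^g)$, and for
$z\in\Zc$ put $\mu^z=\mu^{z\cdot\phi}$.

Let $u\in\Ac(\mu)$. The innovations $B^0$ and $B=(B^i)_{i\ge1}$ are independent
Brownian motions in the observation filtration. The log-likelihood of $x$ is
\[
\int h(u,x)\,\di Y^0-\frac12\int h(u,x)^2\,\di t
+\sum_i\Big(\phi_i(x)Y^i_t-\frac t2\phi_i(x)^2\Big).
\]
Bayes' formula therefore gives $\pi_t=\mu^{Z_t}$, where
\begin{gather}
\di Z_t=b_{u_t}(Z_t)\,\di t+\di B_t+c(u_t)\,\di B^0_t,\qquad Z_0=0,\label{eq:Z}\\
b_v(z)=\mu^z(\phi)+\mu^z(h(v,\cdot))\,c(v)-\tfrac12d(v)-\tfrac12\sum_id^i .\notag
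\end{gather}
The map $b_v:\Zc\to\ell^2$ is bounded and Lipschitz, uniformly in $v$, so
\eqref{eq:Z} determines $Z$. With $\sigma(g,\mu)=(g-\mu(g))\mu$, It\^o's formula
shows that $\pi$ is the measure-valued martingale
\[
\di\pi_t=\sigma(h(u_t,\cdot),\pi_t)\,\di B^0_t
+\sum_i\sigma(\phi_i,\pi_t)\,\di B^i_t .
\]

\section{Weak formulation and main results}\label{sec:res}

\subsection{Weak problem formulation}

\begin{definition}
A \emph{weak control} consists of a filtered probability space, independent
Brownian motions $B^0,B^1,\dots$ in its filtration, and a progressive
$\Uc$-valued process $u$. Its cost is \eqref{eq:cost}, with $\pi_t=\mu^{Z_t}$ and
$Z$ given by \eqref{eq:Z}. The infimum of these costs is $V(\mu)$.
\end{definition}

Every admissible control is a weak control.

\subsection{Associated HJB equation}

For $g\in C(S)$ define, whenever the limit exists,
\begin{equation}\label{eq:L}
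L_gV(\mu)=\lim_{r\to0}
\frac{V(\mu+r\sigma(g,\mu))+V(\mu-r\sigma(g,\mu))-2V(\mu)}{2r^2}.
\end{equation}
For smooth $V$ this equals
$\frac12\iint\frac{\partial^2V}{\partial\mu^2}\,
\di\sigma(g,\mu)\,\di\sigma(g,\mu)$, the operator in \cite{CKW}. The HJB equation
reads
\begin{equation}\label{eq:hjb}
\beta V(\mu)=\sum_{i\ge1}L_{\phi_i}V(\mu)
+\min_{v\in\Uc}\big\{k(\mu,v)+L_{h(v,\cdot)}V(\mu)\big\}.
\end{equation}
We write $\Delta(\mu,v)\ge0$ for the excess of the expression in braces over its
minimum.

\subsection{Our main result}

\begin{theorem}\label{thm:main}
Let Assumption~\ref{ass} hold. There are $\alpha,\vartheta>0$ such that the
following is true.
\begin{enumerate}
\item $V$ is continuous on $\Pc$, and $z\mapsto V(\mu^z)$ is of class
$C^{2,\alpha}$ on $\ell^2$, uniformly in $\mu$. The limits $L_{\phi_i}V(\mu)$ and
$L_{h(v,\cdot)}V(\mu)$ exist and are continuous in $(\mu,v)$. The series in
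\eqref{eq:hjb} converges absolutely and uniformly, and \eqref{eq:hjb} holds at
every $\mu\in\Pc$.
\item Every weak control satisfies
\[
J(u)=V(\mu)+\E\int_0^\infty e^{-\beta t}\Delta(\pi_t,u_t)\,\di t .
\]
Hence it is optimal if and only if $\Delta(\pi_t,u_t)=0$ for
$\P\otimes\di t$-a.e.\ $(\omega,t)$.
\item For every $\mu$ and every Borel map $\hat u:\Pc\to\Uc$ there is a weak
control with $u_t=\hat u(\pi_t)$. In particular, any Borel selection of
minimisers in \eqref{eq:hjb} gives an optimal control in feedback form.
\item For such a selection and $\delta\le1$, the control
$u_t=\hat u(\pi_{\delta\lfloor t/\delta\rfloor})$ is admissible and
$J(u)\le V(\mu)+C\delta^\vartheta$. In particular $V(\mu)=\inf_{\Ac(\mu)}J$.
\end{enumerate}
\end{theorem}

\begin{remark}
Some background is necessary for (1). Remove it and take $S=\Uc=\{0,1\}$,
$h(v,x)=vx$ and $k=v(\frac12-p)$, where $p=\mu(\{1\})$. This is the one-armed
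Brownian bandit \cite{BH}. Its value vanishes up to a threshold $p^*<\frac12$ and
solves $\beta V=\frac12-p+\frac12p^2(1-p)^2V''$ beyond it, so $V''$ jumps at
$p^*$.

We do not claim that the control in (3) belongs to $\Ac(\mu)$. Optimal controls
in that sense fail to exist in related models \cite{BKR}.
\end{remark}

\subsection{Dimension-free estimates}

Fix $0<\lambda\le1\le\Lambda$, and let $\Ab$ be the convex set of symmetric
$n\times n$ matrices satisfying \eqref{eq:class}. We call an $\R^n$-valued
process $Z$ \emph{elliptic} if, on some filtered probability space,
\[
\di Z_t=b_t\,\di t+a_t^{1/2}\,\di W_t,\qquad a_t\in\Ab,\quad|b_t|\le\Lambda,
\]
with $a$ and $b$ progressive. For Borel $\Gamma\subset(0,1)\times\R^n$ put
$m(\Gamma)=\int_0^1\gamma_{0,t}(\Gamma_t)\,\di t$, where $\Gamma_t$ is the
section at time $t$.

\begin{theorem}[Krylov and Krylov--Safonov estimates]\label{thm:KS}
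There is $C=C(\lambda,\Lambda)$ such that every elliptic process with $Z_0=0$
satisfies
\begin{equation}\label{eq:K}
\int_0^1\Ent(\Law(Z_t)|\gamma_{0,t})\,\di t\le C
\end{equation}
and, for every open $\Gamma\subset(0,1)\times\R^n$,
\begin{equation}\label{eq:KS}
\P\big((t,Z_t)\in\Gamma\text{ for some }t\big)\ge C^{-1}m(\Gamma)^C .
\end{equation}
\end{theorem}

\begin{theorem}[H\"older estimate]\label{thm:holder}
There are $\alpha>0$ and $C$, depending only on $\lambda$ and $\Lambda$, with the
following property. Let $\Lc=\frac12\tr(a(x)D^2)+b(x)\cdot D$ have Borel
coefficients with $a(x)\in\Ab$ and $|b(x)|\le\Lambda$. Then, for
$U\in C^2_b(\R^n)$,
\[
|U(x)-U(y)|\le C(\|U\|_\infty+\|\Lc U\|_\infty)\,|x-y|^\alpha .
\]
\end{theorem}

\begin{theorem}[Evans--Krylov estimate]\label{thm:EK}
Let $|\cdot|_*$ be a norm on $\R^n$ with $\E|\xi|_*^2\le1$. Let $a_v\in\Ab$,
$b_v\in C^2(\R^n;\R^n)$ and $f_v:\R^n\to\R$ be such that $a_v$, $b_v(x)$ and
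$f_v(x)$ are continuous in $v\in\Uc$. Suppose that, for all $x,e,v$,
\begin{gather*}
|b_v(x)|\le\Lambda,\qquad|Db_v(x)e|\le\Lambda|e|_*,\qquad
|D^2b_v(x)(e,e)|\le\Lambda|e|_*^2,\\
|f_v(x)|\le\Lambda,\qquad|f_v(x+e)-f_v(x)|\le\Lambda|e|_*,\\
f_v(x+e)+f_v(x-e)-2f_v(x)\le\Lambda|e|_*^2 .
\end{gather*}
Then the equation
\begin{equation}\label{eq:bell}
\beta U=\min_{v\in\Uc}\big\{\tfrac12\tr(a_vD^2U)+b_v\cdot DU+f_v\big\}
\end{equation}
has a bounded classical solution on $\R^n$, which satisfies
\begin{gather*}
|U|+|DU|+\tn{D^2U}\le C,\qquad|U(x)-U(y)|\le C|x-y|_*,\\
\tn{D^2U(x)-D^2U(y)}\le C|x-y|^\alpha .
\end{gather*}
Here $\alpha>0$ and $C$ depend only on $\lambda$, $\Lambda$ and $\beta$.
\end{theorem}

\begin{remark}
In Theorem~\ref{thm:KS} the Hilbert--Schmidt norm cannot be replaced by a
Schatten norm of order $p>2$. Take $a=(1+\eta)\Id$ with $\eta=n^{-1/p}$, so that
$a-\Id$ has Schatten norm one. The entropy in \eqref{eq:K} is then of order
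$n\eta^2\to\infty$. The set
$\Gamma=\{\frac12<t<1,\ |x|^2<nt(1+\eta/2)\}$ has $m(\Gamma)\to\frac12$. By
Doob's inequality for the martingale $|Z_t|^2-nt(1+\eta)$, it is hit with
probability $O(1/(n\eta^2))$.
\end{remark}

\section{Entropy and hitting estimates for elliptic processes}\label{sec:KS}

Ellipticity is preserved by time shifts, by the scaling
$Z\mapsto r^{-1}Z_{r^2\cdot}$ for $r\le1$, and by conditioning on the past at a
stopping time. Since $\|a^{1/2}-\Id\|\le\Lambda$ on $\Ab$,
\begin{equation}\label{eq:close}
\big(\E|Z_t-Z_0-W_t|^2\big)^{1/2}\le2\Lambda\sqrt t,\qquad t\le1 .
\end{equation}
We also use the standard entropy inequality
\begin{equation}\label{eq:ent}
\nu(A)\le\frac{\Ent(\nu|\nu')+\log2}{\log(1/\nu'(A))}.
\end{equation}

\subsection{The entropy bound}

\begin{lemma}\label{lem:ent}
Let $0<t_0<t_1\le\min(2t_0,1)$ and $y\in\R^n$. Let $Z$ be elliptic on $[t_0,t_1]$
with $Z_{t_0}\in L^2$. Then
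\[
\int_{t_0}^{t_1}\Ent(\Law(Z_t)|\gamma_{y,t})\,\di t
\le2\,\Wc_2^2(\Law(Z_{t_0}),\gamma_{y,t_0})+C(t_1-t_0).
\]
\end{lemma}

\begin{proof}
Take $y=0$. Add to $Z$ an independent vector $\sqrt\varepsilon\,\xi$ and shift
time by $\varepsilon\le1$. It suffices to treat this process, because $\Wc_2$
decreases under convolution and entropy is lower semicontinuous.

The variable $\hat Z_t=Z_t/\sqrt t$ now has a smooth, bounded, positive density
$\rho_t$. Put $\bar a=\E[a_t|\hat Z_t=x]\in\Ab$ and
$\bar b=\E[b_t|\hat Z_t=x]$. By It\^o's formula,
\[
\partial_t\rho+\dv(\rho\,\mathsf v)=0,\qquad
t\,\mathsf v=-\frac x2+\sqrt t\,\bar b-\frac{\dv(\bar a\rho)}{2\rho}.
\]
The field $\bar a\rho$ is smooth in $x$. The ratio $\dv(\bar a\rho)/\rho$ is a
conditional expectation of $-\sqrt{t/\varepsilon}\,a_t\xi$, so $\mathsf v$ is
bounded in $L^2(\rho_t)$.

Let $\gamma=\gamma_{0,1}$ and $w(t)=\Wc_2^2(\rho_t,\gamma)$. Let $T$ be the
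Brenier map from $\rho_t$ to $\gamma$. By \cite[Sections~8.3--8.4]{AGS}, $w$ is
absolutely continuous, with $w'=2\int(x-T)\cdot\mathsf v\,\rho$ for a.e.\ $t$.

The map $T$ is the gradient of a finite convex function. Its distributional
derivative is therefore a positive semidefinite measure, whose absolutely
continuous part we call $H$. Integrate by parts against a cut-off, which can be
removed since $T\in L^2(\rho)$, and discard the singular part. This gives
$\int T\cdot\dv(\bar a\rho)\le-\int\tr(\bar aH)\rho$. Hence
\begin{equation}\label{eq:w}
tw'\le-\int(x-T)\cdot x\,\rho+2\Lambda\sqrt{tw}
+\int\tr\big(\bar a(\Id-H)\big)\rho .
\end{equation}
The Monge--Amp\`ere equation $\rho=\gamma(T)\det H$ holds almost everywhere
\cite{McC}. Taking logarithms and integrating, we get
\begin{equation}\label{eq:MA}
\Ent(\rho_t|\gamma)=\int\log\det H\,\rho+\int(x-T)\cdot x\,\rho-\frac w2 .
\end{equation}
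For $a\in\Ab$ and $H\succ0$,
\[
\log\det H+\tr(a(\Id-H))\le\tr(a-\Id)-\log\det a\le\Lambda^2/\lambda .
\]
Indeed, the left side is largest at $H=a^{-1}$, and $s-1-\log s\le(s-1)^2/s$ for
$s>0$. Adding \eqref{eq:w} and \eqref{eq:MA} now yields
\[
tw'(t)+\Ent(\rho_t|\gamma)\le\Lambda^2/\lambda+2t\Lambda^2\le C .
\]
Divide by $t$, integrate, and multiply by $t_1\le2t_0$. The claim follows since
$t\,w(t)=\Wc_2^2(\Law(Z_t),\gamma_{0,t})$.
\end{proof}

To obtain \eqref{eq:K}, apply the lemma on the intervals $[2^{-j},2^{1-j}]$, use
\eqref{eq:close}, and sum over $j\ge1$.

\subsection{Reaching sets of high density}

Fix an open $\Gamma\subset(0,1)\times\R^n$. For an interval $I\subset[0,1]$ with
left endpoint $t_I$, and for $t<t_I$, put
\[
g_I(t,y)=\frac1{|I|}\int_I\gamma_{y,r-t}(\Gamma_r)\,\di r .
\]
This function is continuous. In the next lemma it is essential that $c_0$ does
not depend on $L$ or $R$.

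\begin{lemma}\label{lem:prop}
There is $c_0=c_0(\lambda,\Lambda)\in(0,1)$ such that for all $L,R\ge1$ there is
$\eta=\eta(\lambda,\Lambda,L,R)\in(0,1)$ with the following property. Let
$t\ge0$ and suppose that
\[
|I|\le t_I-t\le L|I|,\qquad|x-y|\le R\sqrt{|I|},\qquad g_I(t,y)\ge1-c_0 .
\]
Then every elliptic process started from $x$ at time $t$ hits $\Gamma$ with
probability at least $\eta$.
\end{lemma}

\begin{proof}
Shift time so that $t=0$, and put $s=|I|$. We first change the measure so that
$Z$ follows a Brownian motion started from $y$. Choose $K\ge1$ with
$R^2e^{-K}+2\Lambda^2/K\le1$, and let $\kappa=K/(s\sqrt\lambda)$. On $[0,t_I]$
define
\[
\di D_t=(a_t^{1/2}-\Id)\,\di W_t+b_t\,\di t-\kappa D_t\,\di t,\qquad D_0=x-y,
\]
and put $\tilde W_t=W_t+\kappa\int_0^{t\wedge t_I}D_r\,\di r$. Then
$Z=y+\tilde W+D$ on $[0,t_I]$.

The variables $D_t$ are uniformly sub-Gaussian. Hence Novikov's criterion holds
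on short intervals, and Girsanov's theorem gives a measure $\Q$ under which
$\tilde W$ is a Brownian motion. In terms of $\tilde W$,
\[
\di D_t=(a_t^{1/2}-\Id)\,\di\tilde W_t+b_t\,\di t-\kappa a_t^{1/2}D_t\,\di t .
\]
It follows that
$\frac{\di}{\di t}\E^\Q|D_t|^2\le-\frac Ks\E^\Q|D_t|^2+2\Lambda^2$. Since
$t_I\ge s$, we obtain
\[
\E^\Q|D_{t_I}|^2\le s,\qquad
\Ent(\Q|\P)=\frac{\kappa^2}2\int_0^{t_I}\E^\Q|D_t|^2\,\di t
\le\frac{K^2L(R^2+1)}{2\lambda}.
\]

After time $t_I$ the process $Z$ is elliptic under $\Q$. Lemma~\ref{lem:ent}
gives
\[
\frac1s\int_I\Ent(\Law_\Q(Z_r)|\gamma_{y,r})\,\di r\le C_0,
\]
where $C_0$ depends only on $\lambda$ and $\Lambda$. Set
$c_0=\exp(-2(C_0+\log2))$. Apply \eqref{eq:ent} to the normalised occupation
measures on $I\times\R^n$ and to the complement of $\Gamma$. It shows that, under
$\Q$, the expected fraction of $I$ spent outside $\Gamma$ is at most $\frac12$.
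So $\Gamma$ is hit with $\Q$-probability at least $\frac12$. By \eqref{eq:ent}
again, it is hit with $\P$-probability at least $\exp(-2(\Ent(\Q|\P)+\log2))$.
\end{proof}

\subsection{Growing a set along Brownian paths}

Put $c=c_0/2$. Choose a power of two $L\ge2$, and then $R\ge1$, such that
\begin{equation}\label{eq:LR}
\frac{L-1}{L+1}\ge1-\frac c4,\qquad Le^{-R^2/(8L+4)}\le\frac c4 .
\end{equation}
Let $\Gamma^+$ be the union of $\Gamma$ with the set of points $(t,x)$, $t>0$,
for which there are a dyadic interval $I\subset[0,1)$ and $y\in\R^n$ with
\[
|I|<t_I-t<(2L+1)|I|,\qquad|x-y|<R\sqrt{|I|},\qquad g_I(t,y)>1-c_0 .
\]
The set $\Gamma^+$ is open. Let $\eta$ be the constant of Lemma~\ref{lem:prop}
for the parameters $2L+1$ and $R$. Stop $Z$ when it hits a compact subset of
$\Gamma^+$, apply the lemma, and let the compact sets exhaust $\Gamma^+$. We get
\begin{equation}\label{eq:chain}
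\P(Z\text{ hits }\Gamma)\ge\eta\,\P(Z\text{ hits }\Gamma^+).
\end{equation}
Call a dyadic interval $I\subset(0,1)$ a \emph{root} if $L|I|\le t_I<2L|I|$. The
roots partition $(0,1)$.

\begin{lemma}\label{lem:grow}
If $g_I(0,0)<1-c$ for every root $I$, then
$m(\Gamma^+)\ge\frac{1-c/2}{1-c}\,m(\Gamma)$.
\end{lemma}

\begin{proof}
Let $B$ be a standard Brownian motion in $\R^n$. For $t<t_I$, the process
\[
M^I_t=g_I(t,B_t)
=\E\Big[\frac1{|I|}\int_I\ind_\Gamma(r,B_r)\,\di r\,\Big|\,\Fc_t\Big]
\]
is a continuous martingale. Put $e_I=t_I-L|I|$. The \emph{window} of a root $I$
is $[0,e_I]$. If $I$ is a half of a root or of one of its dyadic descendants
$\hat I$, its window is $[e_{\hat I},e_I]$. In both cases $t_I-t\le(2L+1)|I|$ for
$t$ in the window.

\underline{Step 1}: We select intervals, starting from the roots. Whenever an
interval $I$ is examined, we shall have $M^I<1-c$ at the beginning of its window.
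There are three cases.
\begin{itemize}
\item If $M^I$ reaches $1-c$ within the window, we select $I$ at the first time
$\tau_I$ at which it does so.
\item If it does not, but a half $I'$ of $I$ has $M^{I'}_{e_I}\ge1-c$, we select
$I$ at time $\tau_I=e_I$.
\item Otherwise we put $\tau_I=e_I$, do not select $I$, and examine its halves.
\end{itemize}
For intervals which are not examined, put $\tau_I=e_I$ too. The selected
intervals are disjoint, and the event $A_I$ that $I$ is selected belongs to
$\Fc_{\tau_I}$. On $A_I$ we have
\begin{equation}\label{eq:sel}
M^I_{\tau_I}\le1-c\le M^{I'}_{\tau_I},
\end{equation}
where $I'$ is $I$ or one of its halves, chosen $\Fc_{\tau_I}$-measurably.

If $(r,B_r)\in\Gamma$, then $M^I_{e_I}\to1$ as $I$ shrinks to $r$, because
$\Gamma$ is open. So $r$ lies in a selected interval. With
$\Sigma=\sum_I|I|\,\P(A_I)$, it follows that
\begin{equation}\label{eq:upper}
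m(\Gamma)=\sum_I|I|\,\E\big[\ind_{A_I}M^I_{\tau_I}\big]\le(1-c)\Sigma .
\end{equation}

\underline{Step 2}: We show that the path spends most of the interval
$I^*=(e_I,t_I-|I|)$ in $\Gamma^+$. Fix $t\in I^*$ and condition on
$\Fc_{\tau_I}$, on the event $A_I$. By \eqref{eq:sel} and Markov's inequality,
$B_t$ lies in the set
\[
O=\{y:g_{I'}(t,y)>1-c_0\}
\]
with probability at least $\frac12$. The conditional law of $B_t$ is Gaussian
with covariance $(t-\tau_I)\Id$, and $t-\tau_I\le(4L+2)|I'|$. By Gaussian
concentration \cite{Le},
\[
\P\big(\mathrm{dist}(B_t,O)\ge R\sqrt{|I'|}\,\big|\,\Fc_{\tau_I}\big)
\le e^{-R^2/(8L+4)}.
\]
Since $|I'|<t_{I'}-t<(2L+1)|I'|$, we have $(t,B_t)\in\Gamma^+$ outside this
event.

\underline{Step 3}: Let $(p,q)$ be a connected component of the union of the
$I^*$ over selected $I$. If $I^*\subset(p,q)$, then $|I|\le(q-p)/(L-1)$ and
$I\subset(p,q+2|I|]$. The selected intervals are disjoint, so those with
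$I^*\subset(p,q)$ have total length at most $(q-p)\frac{L+1}{L-1}$. Therefore
$|\bigcup I^*|\ge\frac{L-1}{L+1}\sum|I|$. Together with Step 2 and \eqref{eq:LR},
this gives
\[
m(\Gamma^+)\ge\Big(\frac{L-1}{L+1}-Le^{-R^2/(8L+4)}\Big)\Sigma
\ge\Big(1-\frac c2\Big)\Sigma .
\]
Comparison with \eqref{eq:upper} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:KS}]
Only \eqref{eq:KS} remains, and we may assume $m(\Gamma)>0$. Put
$\Gamma^{(0)}=\Gamma$ and $\Gamma^{(j+1)}=(\Gamma^{(j)})^+$. Since $m\le1$, the
hypothesis of Lemma~\ref{lem:grow} fails for $\Gamma^{(j)}$ for some
$j\le C\log(1/m(\Gamma))$. By Lemma~\ref{lem:prop}, $Z$ hits $\Gamma^{(j)}$ with
probability at least $\eta$. By \eqref{eq:chain}, it hits $\Gamma$ with
probability at least $\eta^{j+1}$.
\end{proof}

\section{Regularity theory and proof of main result}\label{sec:reg}

\subsection{Gaussian neighbourhoods}

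In high dimension a diffusion leaves every ball almost at once, so balls cannot
be used to localise. We use sets of laws instead. Let $\Nc(x,r)$ be the set of
probability measures $\nu$ with
\[
\Wc_2(\nu,\gamma_{x,s})\le r\quad\text{for some }s\in[0,r^2].
\]
It increases with $r$, and it contains $\delta_y$ whenever $|y-x|\le r$.

\begin{lemma}\label{lem:N}
Let $Z$ be elliptic with $\Law(Z_0)\in\Nc(x,r)$.
\begin{enumerate}
\item If $\P(A)\ge\delta$, then $\Law(Z_0|A)\in\Nc(x,3r/\sqrt\delta)$.
\item If $t\le r^2\le1$, then $\Law(Z_t)\in\Nc(x,3\Lambda r)$.
\item Let $3r^2\le1$, and let $O\subset\R^n$ be open with
$r^{-2}\int_{2r^2}^{3r^2}\gamma_{x,t}(O)\,\di t\ge\frac12$. Then $Z$ visits $O$
before time $3r^2$ with probability at least $c_1=c_1(\lambda,\Lambda)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Enlarging the space, take an $\Fc_0$-measurable $\zeta\sim\gamma_{x,s}$ with
$s\le r^2$ and $\E|Z_0-\zeta|^2\le r^2$.

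(1) We have $\E[|Z_0-\zeta|^2|A]\le r^2/\delta$, and the law of $\zeta$ given $A$
has density at most $1/\delta$ with respect to $\gamma_{x,s}$. Talagrand's
inequality $\Wc_2^2(\nu,\gamma_{x,s})\le2s\Ent(\nu|\gamma_{x,s})$ \cite{Ta} shows
that this law is within $r\sqrt{2\log(1/\delta)}\le2r/\sqrt\delta$ of
$\gamma_{x,s}$.

(2) Compare $Z_t$ with $\zeta+W_t\sim\gamma_{x,s+t}$ and use \eqref{eq:close}.

(3) Put $g(y)=r^{-2}\int_{2r^2-s}^{3r^2-s}\gamma_{y,t}(O)\,\di t$. Then
$\E g(\zeta)\ge\frac12$, so $\P(g(\zeta)\ge\frac14)\ge\frac13$. Also
$\P(|Z_0-\zeta|>3r)\le\frac19$. Since $t\ge r^2$ in the integral, the
Cameron--Martin formula and the Cauchy--Schwarz inequality give
\[
g(y')^2\le e^{|y-y'|^2/r^2}g(y).
\]
Thus $g(Z_0)\ge e^{-9}/16$ with probability at least $\frac29$. On this event,
apply \eqref{eq:KS} conditionally on $\Fc_0$, rescaled to the time interval
$(0,3r^2)$.
\end{proof}

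\subsection{Flattening of submartingales}

Let $\Lc$ be as in Theorem~\ref{thm:holder}. An \emph{$\Lc$-diffusion} is a weak
solution of the corresponding stochastic differential equation. It exists for any
initial law \cite[Section~2.6]{Kr80}, and it is elliptic.

Let $\Hc$ be a Euclidean space and $\Cc\subset\Hc$ a closed convex cone. Let
$\ell$ be a linear form with $|\ell(p)|\le|p|$ on $\Hc$ and $|p|\le2\ell(p)$ on
$\Cc$. We consider $G\in C^2_b(\R^n;\Hc)$ such that
\begin{equation}\label{eq:cone}
\Lc G=p+q,\qquad p(x)\in\Cc,\quad|q(x)|\le K,
\end{equation}
with $p,q$ Borel. Its oscillation is measured by
\[
\omega(r)=\sup_x\sup_{\nu\in\Nc(x,r)}\int|G(y)-G(x)|\,\nu(\di y).
\]

\begin{proposition}\label{prop:flat}
For every $\varepsilon>0$ there is
$\theta=\theta(\varepsilon,\lambda,\Lambda)\in(0,\frac14]$ with the following
property. Let $r\le1$, and let $Z,Z'$ be independent $\Lc$-diffusions with
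initial laws in $\Nc(x,\theta r)$. Then there is $t\le r^2$ such that
\[
\E|G(Z_t)-G(Z'_t)|\le\varepsilon\,(\omega(r)+Kr^2).
\]
\end{proposition}

\begin{proof}
Normalise so that $G(x)=0$ and $\omega(r)+Kr^2=1$. Let $\delta\in(0,1)$, to be
chosen at the end. Put $j_*=\lceil16\delta^{-4}\rceil$,
$\chi=18\Lambda/\sqrt\delta$ and $\theta=\chi^{-j_*-1}$. For $0\le j\le j_*$ set
\[
t_j=(\theta\chi^jr)^2,\qquad\varrho_j=\tfrac12\theta\chi^{j+1}r .
\]
Then $\varrho_j\le r$, and $t_j+3\varrho_j^2\le t_{j+1}\le r^2$ for $j<j_*$. By
Lemma~\ref{lem:N}(1) and (2),
\begin{equation}\label{eq:cond}
\P(A)\ge\delta\quad\Longrightarrow\quad\Law(Z_{t_j}|A)\in\Nc(x,\varrho_j).
\end{equation}
Any event $A$ is contained in one of probability $\max(\P(A),\delta)$. Therefore
\begin{equation}\label{eq:UI}
\E[|G(Z_{t_j})|\ind_A]\le\P(A)+\delta .
\end{equation}
These statements, and those below, apply to $Z'$ as well.

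\underline{Step 1}: We find a range of times on which $G(Z)$ hardly moves. Put
$T=t_{j_*}$. By It\^o's formula,
\[
G(Z_t)=N_t+\int_0^t(p+q)(Z_s)\,\di s,
\]
where $N$ is a continuous martingale. Since $\E|G(Z_0)|$, $\E|G(Z_T)|$ and $KT$
are at most one, $\E\int_0^T\ell(p(Z_s))\,\di s\le3$. Hence
$Q_t=\int_0^t(|p|+|q|)(Z_s)\,\di s$ satisfies $\E Q_T\le7$, and so $\E|N_T|\le8$.

Let $\tau$ be the first time at which $|N|\ge1/\delta$. Doob's inequality gives
$\P(\tau\le T)\le8\delta$. The scalar quadratic variation of $N$ satisfies
$\E\langle N\rangle_{T\wedge\tau}\le\delta^{-2}$. So the increasing process
$\Xi_t=Q_t+\langle N\rangle_{t\wedge\tau}$ has $\E\Xi_T\le8\delta^{-2}$. By the
choice of $j_*$ there is $j<j_*$ such that, for both $Z$ and $Z'$,
\begin{equation}\label{eq:pigeon}
\E[\Xi_{t_{j+1}}-\Xi_{t_j}]\le\delta^2 .
\end{equation}
We take $t=t_j$.

\underline{Step 2}: We treat scalar projections. For $\zeta\in\Hc$ put
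$g=\langle\zeta,G\rangle$ and
\[
\Omega_\zeta=\sup_{t_j\le s\le t_{j+1}}|g(Z_s)-g(Z_t)|,
\]
and define $\Omega'_\zeta$ in the same way from $Z'$. Let $\bar g$ be a median of
$g$ under the probability measure
$\varrho_j^{-2}\int_{2\varrho_j^2}^{3\varrho_j^2}\gamma_{x,s}\,\di s$.

Fix $y>0$, and suppose that $A=\{g(Z_t)>\bar g+y\}$ has probability at least
$\delta$. By \eqref{eq:cond} and Lemma~\ref{lem:N}(3), conditionally on $A$ the
process visits the open set $\{g<\bar g+y/2\}$ during $[t_j,t_{j+1}]$ with
probability at least $c_1$. Thus $c_1\P(A)\le\P(\Omega_\zeta>y/2)$. The lower
tail is handled in the same way, so in all cases
\[
\P(|g(Z_t)-\bar g|>y)\le2\delta+2c_1^{-1}\P(\Omega_\zeta>y/2).
\]
Integrate over $y\in(0,1)$. The median $\bar g$ is the same for $Z$ and $Z'$.
With $D=G(Z_t)-G(Z'_t)$, we therefore get
\begin{equation}\label{eq:scalar}
\E[1\wedge|\langle\zeta,D\rangle|]
\le4\delta+4c_1^{-1}\,\E[1\wedge\Omega_\zeta+1\wedge\Omega'_\zeta].
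\end{equation}

\underline{Step 3}: We average \eqref{eq:scalar} over a standard Gaussian vector
$\zeta$ in $\Hc$. The mean of $\langle\zeta,e\rangle^2$ is $|e|^2$. Use this with
\eqref{eq:pigeon}, applying Doob's $L^2$ inequality to
$\langle\zeta,N_{\cdot\wedge\tau}\rangle$ for each fixed $\zeta$. It shows that
the average of $\E[1\wedge\Omega_\zeta]$ is at most $8\delta+\delta^2+2\delta$.
The three terms come from the event $\{\tau\le T\}$, from $Q$, and from the
stopped martingale.

On the other side, the mean of $1\wedge|\langle\zeta,e\rangle|$ is at least
$\frac14(1\wedge|e|)$. Hence $\E[1\wedge|D|]\le C\delta$. Now apply \eqref{eq:UI}
with $A=\{|D|>1\}$ to obtain $\E|D|\le C\delta$, and choose $\delta$ with
$C\delta\le\varepsilon$.
\end{proof}

\subsection{Proof of the regularity theorems}

Apply Proposition~\ref{prop:flat} with $\Law(Z_0)=\nu\in\Nc(x,\theta r)$ and
$Z'_0=x$. Write $\Theta=\varepsilon(\omega(r)+Kr^2)$. By independence and
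Jensen's inequality, $G(Z_t)$ is within $\Theta$ of a constant in $L^1$. It is
therefore within $2\Theta$ of $\E[G(Z_t)|\Fc_0]$. It\^o's formula now gives
\begin{equation}\label{eq:split}
G(Z_t)-G(Z_0)=\bar p+\Ec,\qquad\E|\Ec|\le2\Theta+Kr^2,
\end{equation}
where $\bar p=\E[\int_0^tp(Z_s)\,\di s|\Fc_0]\in\Cc$. The same decomposition
holds for $Z'$.

Suppose we can show, for both processes, that
\begin{equation}\label{eq:goal}
\E|\bar p|\le C(\Theta+Kr).
\end{equation}
Compare $G(Z_0)$ with $G(x)$ by way of $G(Z_t)$ and $G(Z'_t)$, and take the
supremum over $x$ and $\nu$. This gives
$\omega(\theta r)\le C\varepsilon\,\omega(r)+CKr$. Fix $\varepsilon$ with
$C\varepsilon\le\frac12$ and iterate, using $\theta\le\frac14$ and
$\omega(1)\le2\|G\|_\infty$. With $\theta^\alpha=\frac12$, we obtain
\begin{equation}\label{eq:decay}
\omega(r)\le C(\|G\|_\infty+K)\,r^\alpha,\qquad r\le1 .
\end{equation}

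\begin{proof}[Proof of Theorem~\ref{thm:holder}]
Take $G=U$, $\Cc=\{0\}$ and $K=\|\Lc U\|_\infty$. Then $\bar p=0$, so
\eqref{eq:decay} holds. Apply it with $\nu=\delta_y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:EK}]
\underline{Step 1}: We reduce to smooth solutions. Take the first $N$ points of a
dense sequence in $\Uc$ and mollify the coefficients. Replace the minimum of the
$N$ resulting expressions $H_j$ by
\[
-N^{-1/2}\log\Big(\frac1N\sum_je^{-\sqrt NH_j}\Big)
=\min_w\sum_jw_j\big(H_j+N^{-1/2}\log(Nw_j)\big),
\]
where $w$ ranges over probability vectors. The new equation again has the form
\eqref{eq:bell}, and satisfies the hypotheses with $2\Lambda$ in place of
$\Lambda$. It is smooth, concave and uniformly elliptic. By the
finite-dimensional Evans--Krylov and Schauder theories \cite[Chapter~17]{GT}, it
has a solution with bounded derivatives of all orders.

It suffices to prove the estimates for such solutions, since the Arzel\`a--Ascoli
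theorem then lets us send $N\to\infty$ and remove the mollification. So let $U$
be smooth. The maximum principle gives $\|U\|_\infty\le C$. Put $M=D^2U$ and
\[
K_0=1+\sup|DU|+\sup\tn M<\infty .
\]
Let $v(x)$ be a Borel minimiser in \eqref{eq:bell}, and let $\Lc$ have
coefficients $a_{v(x)}$ and $b_{v(x)}(x)$. Write $F_v=b_v\cdot DU+f_v-\beta U$.

\underline{Step 2}: We verify \eqref{eq:cone} for $G=M$. Here $\Hc$ is the space
of symmetric matrices with norm $\tn\cdot$, the cone $\Cc$ consists of the
positive semidefinite matrices, and $\ell=\tr$.

Jensen's inequality gives $|e|_*\le|e|$, and $\E|\Pi\xi|_*^2\le1$ for every
orthogonal projection $\Pi$. Let $Q$ be a quadratic form with $Q(e,e)\le|e|_*^2$,
and let $\Pi$ project on its positive eigenspace. Then
\begin{equation}\label{eq:goodman}
\tr Q^+=\E\,Q(\Pi\xi,\Pi\xi)\le1 .
\end{equation}
Also $\|Db_v\|^2=\E|Db_v\,\xi|^2\le C$.

Fix $x$ and put $v=v(x)$. The function $\frac12\tr(a_vM)+F_v$ is non-negative and
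vanishes at $x$. Its gradient at $x$ is zero, which gives $|\Lc(DU)|\le CK_0$.
Its Hessian at $x$ is positive semidefinite, that is,
\[
\Lc M+Db_v^\top M+M\,Db_v+DU\cdot D^2b_v+D^2f_v-\beta M\succeq0 .
\]
The matrices $Db_v^\top M$, $DU\cdot D^2b_v$ and $(D^2f_v)^+$ have trace norm at
most $CK_0$. For the first this holds because it is a product of two
Hilbert--Schmidt matrices, and for the others by \eqref{eq:goodman}. Hence
\eqref{eq:cone} holds with $K=CK_0$.

\underline{Step 3}: We verify \eqref{eq:goal}. For an $\Lc$-diffusion and
$t\le1$, It\^o's formula and Step 2 give
\[
\E|U(Z_t)-U(Z_0)|+\E|DU(Z_t)-DU(Z_0)|\le CK_0\sqrt t .
\]
By \eqref{eq:close}, $\E|Z_t-Z_0|_*\le C\sqrt t$. Therefore
\[
\E\sup_v|F_v(Z_t)-F_v(Z_0)|\le CK_0\sqrt t .
\]
The action $v=v(Z_t)$ is a minimiser at $Z_t$ and a competitor at $Z_0$, so
\[
\tr\big(a_v(M(Z_t)-M(Z_0))\big)\le2\,|F_v(Z_t)-F_v(Z_0)| .
\]
Insert \eqref{eq:split}. Since $\bar p\succeq0$, we have
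$\tr(a_v\bar p)\ge\frac\lambda2\tn{\bar p}$. Moreover,
\[
|\tr(a_v\Ec)|\le|\tr\Ec|+\|a_v-\Id\|\,\|\Ec\|\le C\tn\Ec .
\]
Taking expectations yields \eqref{eq:goal}. Thus \eqref{eq:decay} holds, and
\begin{equation}\label{eq:Mdecay}
\omega(r)\le CK_0r^\alpha,\qquad r\le1 .
\end{equation}

\underline{Step 4}: We bound $K_0$. Let $P_t$ be the Brownian semigroup. Bessel's
inequality for the Hermite polynomials of degrees one and two gives, for bounded
$g$,
\[
|DP_tg|\le t^{-1/2}\|g\|_\infty,\qquad
\|D^2P_tg\|\le\sqrt2\,t^{-1}\|g\|_\infty .
\]
For $s\le\frac12$ let $\bar M=\frac1s\int_s^{2s}P_tM\,\di t$. Then
$\tr\bar M=\frac2s(P_{2s}U-P_sU)$, so $\tn{\bar M}\le C/s$. Since
$\gamma_{x,t}\in\Nc(x,\sqrt{2s})$ for $t\le2s$, \eqref{eq:Mdecay} gives
$\tn{M-\bar M}\le CK_0s^{\alpha/2}$. Next, the identity
\[
DU=DP_sU-\frac12\int_0^sDP_t(\tr M)\,\di t
\]
gives $|DU|\le C/\sqrt s+K_0\sqrt s$. Altogether $K_0\le C/s+CK_0s^{\alpha/2}$.
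For $s$ small this yields $K_0\le C$. The H\"older bound for $M$ now follows from
\eqref{eq:Mdecay} with $\nu=\delta_y$.

Finally, \eqref{eq:bell} shows that $w=U(\cdot+e)-U$ satisfies
$\beta w-\Lc w\le C|e|_*$. The maximum principle gives $w\le C|e|_*$.
\end{proof}

\subsection{Proof of main result}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Constants now depend only on the data in Assumption~\ref{ass} and on $\beta$. Fix
$\mu\in\Pc$. Let $b_v$ be as in \eqref{eq:Z}, and put
\[
a_v=\Id+c(v)c(v)^\top,\qquad f_v(z)=k(\mu^z,v).
\]

\underline{Step 1}: We solve \eqref{eq:bell} on $\Zc$. The first two derivatives
of $\mu^z(\phi)$ in a direction $e$ are cumulants of $\phi$ with $e\cdot\phi$.
They are thus bounded in $\ell^2$ by $C|e|_*$ and $C|e|_*^2$. Also, for
$\|g\|_\infty\le1$ and any $\nu\in\Pc$,
\[
\|\nu^g-\nu\|_{TV}\le C\|g\|_\infty,\qquad
\|\nu^g+\nu^{-g}-2\nu\|_{TV}\le C\|g\|_\infty^2 .
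\]
So the truncations of $a_v,b_v,f_v$ to the first $n$ coordinates satisfy the
hypotheses of Theorem~\ref{thm:EK}, with $\lambda=1$ and with $\Lambda$
independent of $n$ and $\mu$. Let $U^n$ be the resulting solutions, viewed as
functions on $\Zc$.

Taylor's formula along lines gives two interpolation inequalities, with
$\theta=\alpha/(2+\alpha)$ and $\eta\le C$.
\begin{itemize}
\item If $\|w\|_\infty\le\eta$ and $Dw$ has $\alpha$-H\"older constant at most
$C$, then $|Dw|\le C\eta^\theta$.
\item If $\|w\|_\infty\le\eta$ and $D^2w$ has $\alpha$-H\"older constant at most
$C$, then $|Dw|$ and the operator norm of $D^2w$ are at most $C\eta^\theta$.
\end{itemize}
Apply the first to $\partial_iU^n$ and the second to $U^n(\cdot+e)-U^n$. We find
\begin{equation}\label{eq:entries}
|\partial_iU^n|\le C\epsilon_i,\qquad
|\partial_{ij}U^n|\le C(\epsilon_i\epsilon_j)^{\theta/2},
\end{equation}
and all these entries are $\theta$-H\"older for $|\cdot|_*$, uniformly in
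$n,i,j$.

Since $\Zc$ is separable, a subsequence of $U^n$ converges pointwise to a
function $U$, together with all first and second partial derivatives. The bounds
\eqref{eq:entries} are summable, so the derivatives converge in $\ell^1$. It
follows that $U$ is $C^{2,\alpha}$ along $\ell^2$ and solves \eqref{eq:bell} at
every point of $\Zc$. Moreover, the function
\[
\tilde\Delta(z,v)=\tfrac12\tr(a_vD^2U)+b_v\cdot DU+f_v-\beta U
\]
is bounded and continuous, has $\min_v\tilde\Delta=0$, and is $\theta/2$-H\"older
in $z$ for $|\cdot|_*$, uniformly in $v$.

\underline{Step 2}: We identify $U$. Consider any process of the form
\begin{equation}\label{eq:gen}
\di Z_t=\tilde b_t\,\di t+\di B_t+\tilde c_t\,\di B^0_t,\qquad
|\tilde b_t|+|\tilde c_t|\le C,
\end{equation}
with deterministic $Z_0\in\Zc$. It\^o's formula for $U^n$ and dominated
convergence give
\begin{equation}\label{eq:dynkin}
U(Z_0)=\E\int_0^\infty e^{-\beta t}
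\Big(\beta U-\tfrac12\tr\big((\Id+\tilde c_t\tilde c_t^\top)D^2U\big)
-\tilde b_t\cdot DU\Big)(Z_t)\,\di t .
\end{equation}
For a weak control this reads
\begin{equation}\label{eq:verif}
J(u)=U(0)+\E\int_0^\infty e^{-\beta t}\tilde\Delta(Z_t,u_t)\,\di t .
\end{equation}

Suppose that at each multiple of $\delta$ we choose measurably a zero of
$\tilde\Delta(Z_t,\cdot)$, and hold it until the next one. This control is
constructed recursively from the observations, so it is admissible. Since
$\E|Z_t-Z_s|_*\le C\sqrt\delta$ for $|t-s|\le\delta$, \eqref{eq:verif} gives
\begin{equation}\label{eq:hold}
J(u)\le U(0)+C\delta^{\theta/4}.
\end{equation}
Hence $U(0)=V(\mu)$. The same argument from the initial point $z$, together with
$(\mu^z)^{z'}=\mu^{z+z'}$, shows that $U(z)=V(\mu^z)$.

\underline{Step 3}: We study the dependence on $\mu$. Let $\mu'$ be another prior,
with coefficients $b'_v,f'_v$, and put
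\[
\Psi(z)=\sup_v\big(|b_v(z)-b'_v(z)|+|f_v(z)-f'_v(z)|\big).
\]
Apply \eqref{eq:dynkin} to the function $U$ for one prior, along a nearly optimal
process for the other. Since $|DU|\le C$, we get
\[
|V(\mu)-V(\mu')|\le C\sup_Z\E\int_0^\infty e^{-\beta t}\Psi(Z_t)\,\di t ,
\]
where the supremum is over processes \eqref{eq:gen} with $Z_0=0$. Taking
$\mu'=\mu^g$ gives
\begin{equation}\label{eq:lip}
|V(\mu^g)-V(\mu)|\le C\|g\|_\infty,\qquad g\in C(S).
\end{equation}
As $\mu'\to\mu$ weakly, $\Psi$ stays bounded and tends to zero uniformly on
compact subsets of $\Zc$. The function $\sum_i\epsilon_i^{1/2}|z_i|$ has compact
sublevel sets in $\Zc$, and its mean at $Z_t$ is at most $C(1+t)$. So $V$ is
continuous.

\underline{Step 4}: We derive \eqref{eq:hjb}. Let $g=e\cdot\phi$ and
$g^2=e'\cdot\phi$ with $e,e'\in\ell^2$. For small $r$ we have
$\mu+r\sigma(g,\mu)=\mu^{g_r}$, where $g_r=\log(1+r(g-\mu(g)))$. Up to an
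additive constant,
\[
g_r=rg+r^2\big(\mu(g)g-\tfrac12g^2\big)+O(|r|^3)
\]
in the supremum norm. By \eqref{eq:lip} and Taylor's formula for $U$, the limit
\eqref{eq:L} exists and
\[
L_gV(\mu)=\tfrac12D^2U(0)(e,e)+DU(0)\cdot\big(\mu(g)e-\tfrac12e'\big).
\]
The convergence has rate $|r|^\alpha$, uniformly in $\mu$ and in bounded $e,e'$.
The difference quotients are continuous by Step 3, and hence so are the limits.

By \eqref{eq:entries},
$|L_{\phi_i}V|\le C(\epsilon_i^\theta+\epsilon_i+|d^i|)$, which is summable.
Summing, we obtain
\[
\sum_iL_{\phi_i}V(\mu)+L_{h(v,\cdot)}V(\mu)
=\tfrac12\tr(a_vD^2U(0))+b_v(0)\cdot DU(0).
\]
So \eqref{eq:bell} at $z=0$ is \eqref{eq:hjb}, which proves (1). The same
computation at $\mu^z$ gives $\tilde\Delta(z,v)=\Delta(\mu^z,v)$. Parts (2) and
(4) now follow from \eqref{eq:verif} and \eqref{eq:hold}.

\underline{Step 5}: We prove (3). Let $Z$ be as in \eqref{eq:gen} with $Z_0=0$.
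Its projections on the first $n$ coordinates are elliptic, with constants
independent of $n$. Rescale \eqref{eq:K} and let $n\to\infty$ to obtain
\begin{equation}\label{eq:Kinf}
\int_0^T\Ent(\Law(Z_t)|\Law(B_t))\,\di t\le C_T .
\end{equation}
Consider the bounded Borel map
\[
\Phi(z)=\big(b_{\hat u(\mu^z)}(z),\,c(\hat u(\mu^z))\big)\in\ell^2\times\ell^2 .
\]
Choose uniformly bounded Lipschitz maps $\Phi^j$, each depending on finitely many
coordinates, which converge to $\Phi$ in $L^2$ of the measure
$\int_0^\infty e^{-t}\Law(B_t)\,\di t$. By \eqref{eq:ent}, for each $T$ there are
numbers $\eta_j\to0$ such that every process satisfying \eqref{eq:Kinf} has
\begin{equation}\label{eq:eta}
\E\int_0^T|\Phi^j-\Phi|^2(Z_t)\,\di t\le\eta_j^2 .
\end{equation}

Let $Z^l$ solve \eqref{eq:gen} with $(\tilde b,\tilde c)=\Phi^l(Z^l)$ and
$Z^l_0=0$. The laws of $(Z^l,B^0,B)$ are tight for coordinatewise locally uniform
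convergence. In any limit $(Z,B^0,B)$, the $B^i$ are independent Brownian motions
in the joint filtration. By lower semicontinuity, $Z$ satisfies \eqref{eq:Kinf}.
In particular $Z_t\in\Zc$ for $\P\otimes\di t$-a.e.\ $(\omega,t)$.

Fix a coordinate and a time $t\le T$. By \eqref{eq:eta}, $Z^l$ satisfies that
coordinate of the equation with coefficients $\Phi^j$ up to an error of $L^2$
norm at most $C_T(\eta_j+\eta_l)$. Since $\Phi^j$ is bounded and continuous, the
stochastic integrals converge in law jointly with the processes as $l\to\infty$
\cite{KP}. So $Z$ satisfies the same equation up to an error $C_T\eta_j$. Let
$j\to\infty$ and use \eqref{eq:eta} for $Z$. This shows that $Z$ solves
\eqref{eq:Z} with $u_t=\hat u(\mu^{Z_t})$.

Finally, $\Delta$ is continuous on the compact space $\Pc\times\Uc$, so Borel
selections of minimisers exist. They are optimal by (2).
\end{proof}

\appendix
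\section{Technical justification of Example~\ref{ex}}\label{app}

We may assume $S\neq\{0\}$. The numbers
$\epsilon_i\le\varepsilon(\kappa/R_0)^{i-1}$ decay geometrically. Moreover
$\phi_i^2=\varepsilon i^{-4}(2i-1)^2\phi_{2i-1}$, so we can take
$|d^i|\le4\varepsilon i^{-2}$. This gives part (1) of Assumption~\ref{ass}.

The coefficient of $x^j$ in $h(v,x)$ is at most $\sqrt KR^{-j}$ in absolute
value. By the Cauchy--Schwarz inequality, the coefficient of $x^j$ in $h(v,x)^2$
is at most $KR^{-j}$. Both are continuous in $v$. The coordinates $c_{j+1}(v)$
and $d_{j+1}(v)$ are these coefficients multiplied by
$\varepsilon^{-1}(j+1)^2R_0^j$. They therefore decay geometrically, uniformly in
$v$, which gives part (2).

The cost in \cite[Example~2.2]{CKW} is the integral against $\mu$ of a jointly
continuous function of $(x,v)$, plus a non-negative multiple of the variance of
$\mu$. It is continuous, concave in $\mu$ and Lipschitz in total variation, which
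gives part (3).

\end{document}
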